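\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Reflection principle for continuous CR mappings]{On the reflection principle for continuous CR mappings between real-analytic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\colon M\to M'$ be a continuous CR mapping of generic full rank between real-analytic hypersurfaces in $\C^{n+1}$. We prove that if $M$ is minimal, then the reflection function of $f$ extends holomorphically across $M$, with no condition on $M'$. This settles a conjecture of Merker. It follows that the graph of $f$ extends as an analytic set if $M'$ is holomorphically nondegenerate, and that $f$ is real-analytic if both hypersurfaces are essentially finite, whether or not they contain complex curves. We also prove a reflection principle along a complex hypersurface $E\subset M$, for mappings which extend to one side of $M$ and do not collapse $E$.

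The main step is a count, on half-discs attached to $M$, of the points where the image of a Segre variety fails to be a graph. The count shows that these points cannot reach $M$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ and $M'$ be connected real-analytic hypersurfaces in $\C^{n+1}$, $n\geq1$, and let $f\colon M\to M'$ be a continuous CR mapping. If $M$ is \emph{minimal} at $p$, that is, contains no complex hypersurface through $p$, then $f$ extends holomorphically to one side of $M$ near $p$ \cite{Tr}. Whenever $f$ has such a one-sided extension, we say that $f$ has \emph{full rank} if the Jacobian $\Jac f$ of the extension is not identically zero. The problem of Schwarz reflection is to decide what can be continued to the other side. We refer to \cite{BER} for the standard notions used below.

Holomorphic coordinates $Z=(z,w)\in\C^n\times\C$ will be called \emph{adapted} at $p$ if $p=0$ and $M$ is given by
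\begin{equation}\label{adapted}
\im w=\phi(z,\bar z,\re w),\qquad \phi(0)=0,\quad d\phi(0)=0 .
\end{equation}
This equation can be solved as $w=Q(z,\bar Z)$ with $Q$ holomorphic. The \emph{Segre variety} of a point $Z_0$ is $\{w=Q(z,\bar Z_0)\}$, and $M$ is \emph{essentially finite} at $p$ if no other point near $p$ has the same Segre variety as $p$. A hypersurface without complex curves is essentially finite, and an essentially finite one is minimal. For $n\geq2$, both converses fail. Primes will denote the corresponding objects for $M'$ at $p'=f(p)$.

For smooth mappings, the reflection principle goes back to Pinchuk \cite{P} and Lewy \cite{Lew}. It was extended to essentially finite hypersurfaces in \cite{BJT}, \cite{BR}, \cite{DF}, and to diffeomorphisms of minimal hypersurfaces by Merker \cite{Me}. These proofs differentiate $f$ along $M$. Continuous mappings were treated by Pinchuk and Tsyganov \cite{PT} in the strictly pseudoconvex case and by Huang \cite{Hu} in $\C^2$. Diederich and Pinchuk \cite{DP2} then proved that \emph{if neither $M$ nor $M'$ contains a complex curve, every continuous CR mapping $M\to M'$ extends holomorphically}. Edigarian \cite{Ed} has recently used this theorem to extend proper mappings between bounded real-analytic domains. Our first result allows complex curves in both hypersurfaces.

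\begin{Thm}\label{Main-1}
Let $f\colon M\to M'$ be a continuous CR mapping between real-analytic hypersurfaces in $\C^{n+1}$. Assume that $M$ is essentially finite at $p$, that $M'$ is essentially finite at $f(p)$, and that $f$ has full rank. Then $f$ extends holomorphically to a neighborhood of $p$.
\end{Thm}

If $M$ is only minimal, then $f$ need not extend, and no finite amount of smoothness helps.

\begin{Ex}\label{Ex-1}
Let $M,M'\subset\C^3$ be given by
\[
\im w=|z_1|^2+|z_2^2w^{2k+1}|^2,\qquad \im w'=|z_1'|^2+|z_2'|^4 .
\]
Then $f=(z_1,z_2w^{k+1/2},w)$ is a CR mapping of class $C^k$ and of full rank which is not real-analytic at $0$. The functions $f_1$, $f_2^2$ and $f_3$, which are the ones that enter the equation of $M'$, do extend.
\end{Ex}

The last observation holds in general. The \emph{reflection function} of $f$ is
\begin{equation}\label{Phi}
\Phi(z',\zeta):=Q'(z',\bar f(\zeta)),\qquad\text{where }\bar f(\zeta):=\ov{f(\bar\zeta)} .
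\end{equation}
Up to conjugation, this is the function studied in \cite{Me}. It records the Segre variety of the image point. We write $f=(F,G)\in\C^n\times\C$, and say that $\Phi$ \emph{extends at} $q\in M$ if it extends holomorphically to a neighborhood of $(F(q),\bar q)$. The following is our principal result.

\begin{Thm}\label{Main-2}
Let $f\colon M\to M'$ be a continuous CR mapping between real-analytic hypersurfaces in $\C^{n+1}$. Assume that $M$ is minimal at $p$ and that $f$ has full rank. Then the reflection function of $f$ extends at $p$. Moreover, for $Z$ near $p$ on the side to which $f$ extends, $\dist(f(Z),M')$ is comparable to $\dist(Z,M)$.
\end{Thm}

The first assertion is Conjecture 10.2 of \cite{Me}, where it is proved for $C^\infty$ diffeomorphisms. The rank condition cannot be dropped. To see this, take $n\geq2$ and compose the projection $S^{2n-1}\times\C\to S^{2n-1}$ with one of the nonsmooth continuous CR mappings $S^{2n-1}\to S^{2n+1}$ of Dor \cite{Do}. For the first part of the next statement, compare Corollary 1.13 and Conjecture 10.3 in \cite{Me}.

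\begin{Cor}\label{Cor}
Let $f$ be as in Theorem $\ref{Main-2}$. If $M'$ is holomorphically nondegenerate, then the graph of $f$ is contained, near $(p,f(p))$, in a complex analytic set of dimension $n+1$. If $M'$ is finitely nondegenerate at $f(p)$, then $f$ extends holomorphically to a neighborhood of $p$.
\end{Cor}

At a nonminimal point, even a $C^\infty$ CR mapping may extend to neither side. Ebenfelt \cite{E} discusses such examples and gives conditions which exclude them. We shall instead assume extension to one side, and ask only for continuity.

\begin{Thm}\label{Main-3}
Let $f\colon M\to M'$ be a continuous CR mapping between connected real-analytic hypersurfaces in $\C^{n+1}$, where $M$ is not Levi flat and contains a connected complex hypersurface $E$ through $p$. Assume that $f$ extends holomorphically to one side of $M$ near $p$, and that
\begin{enumerate}
\item[(i)] $f$ has full rank;
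\item[(ii)] the holomorphic mapping $f|_E$ has rank $n$ at some point.
\end{enumerate}
Then the reflection function of $f$ extends at $p$. If $M'$ is holomorphically nondegenerate, then $f$ extends holomorphically to a neighborhood of $E$.
\end{Thm}

For $n=1$ this is due to Ebenfelt and Huang \cite{EH}. In higher dimensions, Huang, Merker and Meylan \cite{HMM} proved that $f$ extends if it is of class $C^1$, $f|_E$ is finite and $M'$ is weakly essential (see also Remark \ref{rank}). Condition (ii) cannot be omitted.

\begin{Ex}\label{Ex-2}
Let $k\geq1$ and $w=u+iv$. After the substitution $v=u^2s$, the equation $v=|z|^2|w|^{2k}\exp(-2v/|w|^2)$ can be solved for $s\geq0$ as a real-analytic function of $(z,u)$ near $0$. Let $M\subset\C^2$ be the hypersurface $v=u^2s$. Then $f=(zw^ke^{-i/w},w)$ is holomorphic above $M$, is continuous up to $M$, has full rank, and maps $M$ into $\{\im w'=|z'|^2\}$. It collapses $E=\{w=0\}$ to a point, and neither $f$ nor $\Phi$ extends at $0$.
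\end{Ex}

The idea of the proof of Theorem \ref{Main-2} is as follows. A smooth CR mapping pulls back a characteristic form of $M'$ to a multiple $A$ of one of $M$. Without any smoothness, $A$ still makes sense as a meromorphic function on half of the complexification of $M$. So do the Taylor coefficients of the images of the Segre varieties, and the obstacle to reflection is that these coefficients may have poles. We choose half-discs, attached to the part of $M$ where the theorem is already known, on which every such pole is a pole of $A$. The boundary values of $A$ are almost real. Hence a pole which runs into $M$ forces $A$ to grow almost like the inverse square of the distance, whereas Cauchy's estimates allow only the first power. This propagates the conclusion along $M$, and a scaling argument provides a starting point.

\section{Regular points of CR mappings}\label{sec-reg}

From now on we work locally. We put $N=n+1$ and let $M=\{\rho=0\}$ be a real-analytic hypersurface in an open set $U\subset\C^N$, with $D=\{\rho<0\}$ connected and $\bar D:=D\cup M$. The mapping $f$ is continuous on $\bar D$ and holomorphic in $D$, with $f(M)\subset M'$ and $\Jac f\not\equiv0$.

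\begin{Def}
A point $q\in M$ is \emph{regular} if $\Phi$ extends at $q$ and $d_\zeta\Phi(F(q),\bar q)\neq0$.
\end{Def}

Equivalently, there is a holomorphic germ $e(Z',\zeta)$ at $(f(q),\bar q)$, with $d_{Z'}e\neq0$ and $d_\zeta e\neq0$, such that $\{e(\cdot,\bar Z)=0\}$ is the Segre variety of $f(Z)$ for $Z\in\bar D$ near $q$. If we omit the condition $d_\zeta e\neq0$, we obtain a description of the extendability of $\Phi$. Thus both notions are independent of the coordinates, and both are open conditions on $q$. If $f$ is holomorphic near $q$, then $q$ is regular exactly when $f$ is CR transversal at $q$.

Theorem \ref{Main-2} rests on the following two results.

\begin{Thm}\label{propagate}
Let $M$ be minimal at $p$. Let $b$ be a smooth real function on $M$ with $b(p)=0$, whose differential does not vanish on the complex tangent space $T^c_pM$. If all points near $p$ where $b>0$ are regular, then $p$ is regular.
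\end{Thm}

\begin{Thm}\label{dense}
If $M$ is connected and not Levi flat, then the regular points are dense in $M$.
\end{Thm}

The division into these two steps, and the passage from a family of transversal discs to a full neighborhood, follow Merker's treatment of smooth diffeomorphisms \cite{Me}. The poles that concern us do not occur in that case.

\section{Preliminaries}\label{prelim}

Fix $p\in M$ and adapted coordinates at $p$ and $p'$, with $\rho=\phi-\im w$ and $U$ a small box about $0$. A real defining function of $M'$ can be written as
\begin{equation}\label{unit}
\rho'(Z',\zeta')=i\,u(Z',\zeta')\,(w'-Q'(z',\zeta')),\qquad u(0)=1 .
\end{equation}
We fix a small $R>0$ and shrink $U$ so that, for $Z\in\bar D$ and $|z'|\leq2R$ in the maximum norm,
\begin{equation}\label{small}
|Q'(z',\ov{f(Z)})|\leq1,\qquad |F(Z)|<R/8,\qquad |\arg u(f(Z),\ov{f(Z)})|\leq1/10 .
\end{equation}

Write $\zeta=(\chi,\tau)$. The complexification of $M$ is $\cM=\{w=Q(z,\zeta)\}=\{\tau=\bar Q(\chi,Z)\}$, and $(Z,\chi)$ are coordinates on it. Let $\cM^+=D\times P\subset\cM$, where $P$ is a polydisc containing $\bar z$ for all $Z\in U$. We shall use the following \emph{uniqueness principle}: a function which is holomorphic on $\cM^+$ near $(q,\bar q)$, is continuous up to $M\times P$, and vanishes at the points $(Z,\bar Z)$ with $Z\in M$, is zero near $(q,\bar q)$. Indeed, it vanishes for $\chi=\bar z$ by boundary uniqueness in the variable $w$, and hence for all $\chi$.

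Put $\theta=-2i\,\partial_Z\rho(Z,\zeta)$. This form is real on $M$. A real-analytic curve $\gamma$ in $M$ is called \emph{transversal} if $\theta(\gamma')>0$. Its complexification maps a half-disc $H=\{|t|<r,\ \im t>0\}$ into $D$, and $\hat\gamma(t):=(\gamma(t),\bar\gamma(t))$ maps $H$ into $\cM^+$. Every adapted coordinate system with $D=\{\im w>\phi\}$ provides transversal curves
\begin{equation}\label{gammaz}
\gamma_z(t)=(z,\,t+i\phi(z,\bar z,t)).
\end{equation}

The vector fields $L_j=\partial_{z_j}+Q_{z_j}(z,\zeta)\partial_w$ span the tangent spaces of the Segre variety $\{w=Q(z,\zeta)\}$. Let $\Delta=\det(L_jF_k)$. At a point $(Z,\zeta)\in\cM^+$ where $\Delta\neq0$, the mapping $f$ sends the germ at $Z$ of this variety onto a graph
\[
w'=\sum_{\alpha}c_\alpha(Z,\zeta)\,(z'-F(Z))^\alpha .
\]
Each $\Delta^{2|\alpha|}c_\alpha$ is a polynomial in the derivatives $L^\beta f$. We write $c=(c_1,\dots,c_n)$ for the coefficients of order one. The covector $dG-c\cdot dF$ annihilates the $L_j$, so we can define a function $A$ by the first of the equations
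\begin{equation}\label{defA}
dG-c\cdot dF=A\,\theta,\qquad \Jac f=-2i\rho_w\,\Delta A .
\end{equation}
The second one follows by computing $\Jac f$ in the basis $L_1,\dots,L_n,\partial_w$.

\begin{Lem}\label{atreg}
Suppose that $\Phi$ extends at $q\in M$. Then $\Delta\not\equiv0$, and on $\cM^+$ near $(q,\bar q)$ we have
\begin{equation}\label{ident}
G=\Phi(F,\zeta),\quad c_\alpha=\frac1{\alpha!}\partial_{z'}^\alpha\Phi(F,\zeta),\quad -2i\rho_wA=\Phi_\tau(F,\zeta)\,\bar Q_w .
\end{equation}
In particular, $A$ and all the $c_\alpha$ are holomorphic there and continuous up to $M\times P$. Moreover,
\begin{enumerate}
\item[(a)] $q$ is regular if and only if $A(q,\bar q)\neq0$, and in any case $q$ is a limit of regular points;
\item[(b)] $|c_\alpha(q,\bar q)|\leq R^{-|\alpha|}$;
\item[(c)] $u(f(q),\ov{f(q)})\,A(q,\bar q)$ is real.
\end{enumerate}
\end{Lem}

\begin{proof}
The first identity holds on $M$, and hence by the uniqueness principle. Applying $L_j$ and $\partial_w$ to it gives $\Jac f=\Delta\Phi_\tau\bar Q_w$. Thus $\Delta\not\equiv0$, and the other two identities follow. Differentiation in $\chi$ gives $\Phi_\chi+\Phi_\tau\bar Q_\chi=0$, which proves the first part of (a). The second part follows from the uniqueness principle, since $A\not\equiv0$. Statement (b) is Cauchy's estimate for $Q'$.

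Let $\gamma$ be a transversal curve with $\gamma(0)=q$. Put $\psi(z',s)=\Phi(z',\bar\gamma(s))$, and write $F(t)$ for $F(\gamma(t))$. Then $G(\gamma(t))=\psi(F(t),t)$, so
\begin{equation}\label{Apsi}
A(\hat\gamma(t))\,\theta(\gamma'(t))=\psi_s(F(t),t).
\end{equation}
For small $t,s\in\bar H$, equation \eqref{unit} gives
\begin{equation}\label{K}
K(t,s):=\rho'\big(f(\gamma(t)),\ov{f(\gamma(s))}\big)=iu\cdot\big(\psi(F(t),t)-\psi(F(t),\bar s)\big).
\end{equation}
Since $\rho'$ is real, $K(s,t)=\ov{K(t,s)}$. For real $t\neq s$, the quotient $K(t,s)/(i(t-s))$ has the same symmetry. Its limit $u\psi_s$ as $t,s\to0$ is therefore real, and (c) follows from \eqref{Apsi}.
\end{proof}

Suppose that $M$ has a regular point. Then $a:=1/A$ and the $c_\alpha$ are meromorphic on $\cM^+$. Let $V\subset D$ be the union of those irreducible components $W$ of $\{\Jac f=0\}$ for which $a$ or some $c_\alpha$ has a pole along $W\times P$.

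\begin{Lem}\label{poles}
The closure of $V$ contains no regular point. On $(D\setminus V)\times P$, the functions $a$ and $ac_1,\dots,ac_n$ are holomorphic. Near any point of this set where $a\neq0$, all the $c_\alpha$ are holomorphic and satisfy $|c_\alpha|\leq C^{|\alpha|+1}$ for some $C$.
\end{Lem}

\begin{proof}
The first assertion follows from Lemma \ref{atreg}. By \eqref{defA} and Cramer's rule, $a\Jac f$ and $ac_j\Jac f$ are holomorphic, so the second assertion follows from the definition of $V$. The poles of $c_\alpha$ lie in $\{\Delta=0\}$. Where $a$ is holomorphic and nonzero, this set coincides with $\{\Jac f=0\}$, so $c_\alpha$ has no poles there outside $V\times P$. The bound is Cauchy's estimate near points where $\Delta\neq0$. At the other points it follows from the maximum principle on small discs whose boundaries avoid $\{\Delta=0\}$.
\end{proof}

In the absence of poles, we can reflect along a curve.

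\begin{Lem}\label{curve}
Let $\gamma$ be a transversal curve such that $\gamma(t)$ is regular for real $t$ with $0<|t|\leq r$. Suppose that each $c_\alpha\circ\hat\gamma$ is bounded and holomorphic in $H$, continuous on $\bar H\setminus\{0\}$, and at most $C_1^{|\alpha|+1}$ in modulus on the semicircle. Then $\Phi(z',\bar\gamma(t))$, which is defined for $\im t\leq0$, extends to a bounded holomorphic function on $\{|z'|<R/8,\ |t|<r_1\}$. The bound and $r_1>0$ depend only on $C_1$, $r$ and $R$.
\end{Lem}

\begin{proof}
By Lemma \ref{atreg}(b) and the two-constants theorem, $|c_\alpha\circ\hat\gamma|\leq C(2/R)^{|\alpha|}$ on a smaller half-disc. By \eqref{small}, the series $\sum c_\alpha(\hat\gamma(t))(z'-F(\gamma(t)))^\alpha$ converges uniformly there. For real $t\neq0$ it is the Taylor series of $\Phi(\cdot,\bar\gamma(t))$. The two functions glue by Morera's theorem, and the singularity at $t=0$ is removable.
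\end{proof}

To pass from curves to open sets, we use a form of Hartogs' lemma.

\begin{Lem}\label{hartogs}
Let $Y\subset\C^d$ be a polydisc about $0$, let $|t_0|=\eta>0$, and let $e(y,t)$ be bounded and holomorphic on $Y\times\{|t-t_0|<\eta/2\}$. Suppose that for $y$ in a set $S\subset Y$, the functions $e(y,\cdot)$ extend holomorphically to $\{|t|<r\}$ with a common bound. Assume one of the following:
\begin{enumerate}
\item[(a)] near $0$, the set $S$ contains a nonempty open cone of $\C^d$ or of $\R^d$ with vertex $0$, and $4\eta\leq r$;
\item[(b)] $S$ has interior points, and $\eta$ is sufficiently small in terms of $Y$, $S$ and $r$.
\end{enumerate}
Then $e$ extends holomorphically to $Y_1\times\{|t-t_0|<2\eta\}$ for some neighborhood $Y_1$ of $0$.
\end{Lem}

\begin{proof}
Write $e=\sum e_j(y)(t-t_0)^j$. Then $|e_j|\leq C(\eta/2)^{-j}$ on $Y$ and $|e_j|\leq C(r-\eta)^{-j}$ on $S$. The two-constants theorem gives $|e_j|\leq C\big((\eta/2)^{1-\kappa}(r-\eta)^\kappa\big)^{-j}$ near $y=0$. In case (b), this holds with some $\kappa>0$ depending only on $Y$ and $S$. In case (a), we may assume after a linear change that $S\supset(0,\eps)^d$. Applying the theorem to a slit disc in each variable in turn, we can then take $\kappa$ as close to $1$ as we please. In both cases the radius of convergence exceeds $2\eta$.
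\end{proof}

\section{Proof of Theorem \ref{propagate}}

We start from normal coordinates at $p$ (\cite{BER}, Chapter IV). After a linear change of $z$, and after adding a multiple of $w$ to $z_1$, we have $db(0)=d\re z_1$. Since $M$ is minimal at $p$,
\[
\phi=\phi_m(z,\bar z)+O\big(|z|^{m+1}+|z||\re w|+|\re w|^2\big),
\]
where $\phi_m\not\equiv0$ is a homogeneous polynomial of degree $m\geq2$ without pluriharmonic terms. We form the objects of Section \ref{prelim} in these coordinates. Let
\[
\beta=\re z_1-C_0|Z|^2,\qquad B=\{\beta>0\}.
\]
For large $C_0$, the set $B$ is a small ball in $U$ and all points of $B\cap M$ are regular. Also, $B\setminus\bar D$ is star-shaped, because $\phi$ has a small Lipschitz constant on $B$.

We first construct a disc which will keep us away from $V$.

\begin{Lem}\label{disc}
There are a sign $\sigma=\pm1$, a constant $c_0>0$ and a polynomial mapping $\Gamma\colon\C\to\C^N$ with $\Gamma(1)=0$ such that
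\[
\beta(\Gamma(\xi))\geq c_0|\xi-1|^2,\qquad \sigma\rho(\Gamma(\xi))\geq c_0|\xi-1|^2\qquad\text{for }|\xi|=1,
\]
and the outward radial derivative of $\sigma\rho\circ\Gamma$ at $\xi=1$ is positive.
\end{Lem}

\begin{proof}
Let $\mathcal P_d$ be the real vector space of polynomial mappings $h\colon\C\to\C^n$ of degree at most $d$ with $h(1)=0$ and $h_1'(1)\in\R$. On $\mathcal P_d$ consider the real polynomial
\[
\kappa(h)=\frac1\pi\int_{|\xi|=1}\frac{\phi_m(h,\bar h)}{|\xi-1|^2}\,|d\xi| .
\]
We claim that $\kappa\not\equiv0$ for large $d$. Suppose otherwise. Choose $v\in\C^n$ and $j,l\geq1$ such that the part of $\phi_m$ of bidegree $(j,l)$ does not vanish at $v$. Take $h=(1-\xi)^2k(\xi)v$, where $k$ is a scalar polynomial. Replacing $k$ by $e^{i\vartheta}k$ separates the bidegrees, so
\[
\int_{|\xi|=1}(1-\xi)^{2j-1}(1-\bar\xi)^{2l-1}\,k^j\bar k^l\,|d\xi|=0\quad\text{for all }k.
\]
Polarizing in $k$ and inserting monomials, we find that all Fourier coefficients of $(1-\xi)^{2j-1}(1-\bar\xi)^{2l-1}$ vanish. This is absurd.

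We can therefore choose $h\in\mathcal P_d$ with $\kappa=\kappa(h)\neq0$ arbitrarily close to $(1-\xi,0,\dots,0)$. On the circle, $\re h_1$ vanishes to second order at $1$ and $\re(1-\xi)=|\xi-1|^2/2$, so we may assume $\re h_1\geq|\xi-1|^2/4$ there. Let $g_0$ be the polynomial with $g_0(1)=0$ and $\im g_0=\phi_m(h,\bar h)$ on the circle. By Poisson's formula, the radial derivative of $\im g_0$ at $1$ is $-\kappa$. Put
\[
\Gamma=\big(\eps h,\ \eps^m(g_0-\tfrac i2\kappa(1-\xi))\big).
\]
On the circle, $\rho\circ\Gamma=(\eps^m\kappa/4+O(\eps^{m+1}))|\xi-1|^2$ and $\beta\circ\Gamma\geq(\eps/4-O(\eps^2))|\xi-1|^2$. The radial derivative of $\rho\circ\Gamma$ at $1$ is $\eps^m\kappa/2$. We take $\eps$ small and let $\sigma$ be the sign of $\kappa$.
\end{proof}

Let $v\neq0$ be small with $\sigma\,d\rho_0(v)\geq c_1|v|$, where $c_1>0$ is fixed. Then on the unit circle
\begin{equation}\label{shift}
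\sigma\rho(\Gamma+v)\geq c_0|\xi-1|^2+c_1|v|-C|v|(|\xi-1|+|v|)>0 .
\end{equation}
The same statement holds with $\beta$ in place of $\sigma\rho$.

Suppose first that $\sigma=-1$. For $s<1$ close to $1$, inequality \eqref{shift} applies to $v=-\Gamma(s)$, so the boundary of the disc $\Gamma-\Gamma(s)$ lies in $D$. Let $\tilde f(Z)$ be the Poisson integral at $s$ of $\xi\mapsto f(Z+\Gamma(\xi)-\Gamma(s))$. Fix $(0,iy_0)\in D$ in advance and take $C_0$ large. Then $\tilde f$ is holomorphic near the segment from $0$ to $(0,iy_0)$. It equals $f$ near the upper end, where the whole translated disc lies in $D$. Thus $f$ extends holomorphically across $p$. By \cite[Theorem 1.1]{ES}, a holomorphic mapping with $\Jac f\not\equiv0$ between hypersurfaces of the same dimension is CR transversal at each point where the source is of finite type. Hence $p$ is regular.

From now on $\sigma=1$. Choose $v_0\notin\C\,\Gamma'(1)$ with $d\beta_0(v_0)>0$ and $d\rho_0(v_0)>0$, and a complex hyperplane $\Pi$ which contains $v_0$ but not $\Gamma'(1)$. Let $\cC\subset\Pi$ be a narrow open cone about $v_0$, truncated close to its vertex $0$. For $v\in\cC$, the boundary of the disc $\Gamma+v$ lies in $B\setminus\bar D$ by \eqref{shift}, and the disc lies in $B$ by convexity.

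By Lemma \ref{poles}, $V\cap B$ is closed in $B$, so it is the zero set of a holomorphic function on $B$. This function has a logarithm on $B\setminus\bar D$. By the argument principle, the discs $\Gamma+v$, $v\in\cC$, do not meet $V$. By Hurwitz's theorem and the strict convexity of $B$, we also have $\Gamma(\xi)\in B\setminus V$ for $|\xi|\leq1$, $\xi\neq1$.

The mapping $(v,\xi)\mapsto v+\Gamma(\xi)$ is biholomorphic near $(0,1)\in\Pi\times\C$. We introduce new adapted coordinates, with $z=v$ and with $w$ a linear function of $(v,\xi-1)$, and let $\gamma_z$ be the curves \eqref{gammaz} in these coordinates. The objects $a$, $c_\alpha$ and $V$ are left unchanged. Near $(0,1)$, the function $\rho(z+\Gamma(\xi))$ increases with $|\xi|$. Hence, for $z\in\cC\cup\{0\}$, such a point $z+\Gamma(\xi)$ lies in $\bar D$ only if $|\xi|\leq1$. For a small half-disc $H$ we conclude that
\[
\gamma_z(t)\in B\setminus V\quad\text{for }z\in\cC\cup\{0\},\ t\in\bar H,\ (z,t)\neq(0,0).
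\]
By Lemmas \ref{atreg} and \ref{poles}, the functions $a_z(t):=a(\hat\gamma_z(t))$ and $(ac_j)(\hat\gamma_z(t))$ are continuous on this set of $(z,t)$ and holomorphic in $t\in H$. For real $t$, the number $a_z(t)$ is nonzero and its argument is within $1/10$ of $\pi\Z$.

We come to the main point of the proof.

\begin{Lem}\label{count}
After shrinking $H$ and $\cC$, the function $a_z$ has no zeros in $\bar H$ for $z\in\cC$, and $a_0$ has none in $\bar H\setminus\{0\}$. Moreover, $|a_0(iy)|\leq Cy^{-1/2}$ for small $y>0$.
\end{Lem}

\begin{proof}
Choose the radius of $H$ so that $a_0\neq0$ on the semicircle. As $z\to0$ in $\cC$, the variation of $\arg a_z$ along the semicircle converges, while the variation along the diameter is at most $1/5$. So the number $k$ of zeros of $a_z$ in $H$ is constant for small $z\in\cC$. By Hurwitz's theorem, $a_0$ has at most $k$ zeros. We shrink $H$ so that $a_0$ has none, and redefine $k$ accordingly. The zeros $t_1,\dots,t_k$ of $a_z$ then tend to $0$ with $z$. We must show that $k=0$.

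Write
\[
a_z(t)=\pm e^{h_z(t)}\prod_{\nu=1}^k(t-t_\nu)(t-\bar t_\nu).
\]
The product is positive on the diameter, so we can choose the sign and $h_z$ with $|\im h_z|\leq1/10$ there. On the semicircle, the $h_z$ are uniformly bounded. Hence $|\im h_z|\leq1/5$ on a smaller half-disc independent of $z$. The Schwarz lemma for the disc $|t-iy|<y$ then gives $|h_z'(iy)|\leq1/(2y)$ for small $y$. Integrating and letting $z\to0$, we obtain
\begin{equation}\label{upper}
|a_0(iy)|\leq Cy^{2k-1/2}.
\end{equation}

On the other hand, $c_j(\hat\gamma_z(t))\prod_\nu(t-t_\nu)/(t-\bar t_\nu)$ is holomorphic in $H$ and continuous on $\bar H$. It is bounded independently of $z$ on the semicircle, and also on the diameter by Lemma \ref{atreg}(b). Applying the maximum principle and letting $z\to0$, we see that $c_j\circ\hat\gamma_0$ is bounded in $H$. Now \eqref{defA} and Cauchy's estimate for the bounded mapping $f\circ\gamma_0$ give $|A(\hat\gamma_0(iy))|\leq C/y$, that is, $|a_0(iy)|\geq y/C$. Comparison with \eqref{upper} shows that $k=0$.
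\end{proof}

By Lemmas \ref{atreg} and \ref{poles} and compactness, a bound $|c_\alpha\circ\hat\gamma_z|\leq C_1^{|\alpha|+1}$ holds on the semicircle for all small $z$. Lemma \ref{curve} shows that, for $z\in\cC$ and $|z'|<R/8$, the function $\tau\mapsto\Phi(z',\bar z,\tau)$ extends to a fixed disc about $0$ with a fixed bound. We apply Lemma \ref{hartogs}(a) with $y=(z',\chi)$, $t=\tau$ and $t_0=-i\eta$, and conclude that $\Phi$ extends at $p$.

It remains to see that $A(p,\bar p)\neq0$. Suppose otherwise, and use \eqref{Apsi} and \eqref{K} with $\gamma=\gamma_0$. Then $\psi_s(0,0)=0$, so $K(0,s)=O(|s|^2)$. By symmetry $K(t,0)=O(|t|^2)$, which means that
\[
\psi(F(t),t)-\psi(F(t),0)=O(|t|^2).
\]
Taylor's formula gives $\psi_s(F(t),t)=O(|t|)$. Thus $|a_0(iy)|\geq1/(Cy)$, contrary to Lemma \ref{count}. This proves Theorem \ref{propagate}.\qed

\section{Proof of Theorem \ref{dense}}

It suffices to find a regular point in any given open subset of $M$. By Lemma \ref{atreg}(a), it is even enough to find a point at which $\Phi$ extends. We shall move $p$ and shrink neighborhoods freely. We may assume that the Levi form of $M$ has constant rank $k\geq1$. We may also assume that $D$ is pseudoconvex along $M$, since otherwise $f$ itself extends across some point.

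We adapt three devices from the theory of pseudoconvex domains: the push-forward of plurisubharmonic functions (see e.g.\ \cite{R}), Pinchuk's scaling (see \cite{PT}), and Webster's reflection of tangent hyperplanes \cite{W}. The first lemma collects classical facts on the Levi foliation.

\begin{Lem}\label{charts}
The hypersurface $M$ has a real-analytic foliation by complex manifolds of dimension $n-k$, tangent to the Levi kernel. For $q\in M$ near $p$, there are holomorphic coordinates $(x,\xi,w)\in\C^k\times\C^{n-k}\times\C$ centered at $q$, defined on a fixed neighborhood of $p$ and depending continuously on $q$, in which the leaf through $q$ is $\{x=0,\ w=0\}$ and $D$ is given by
\begin{equation}\label{model}
\im w>|x|^2+O\big(|\xi||x|^2+|x|^3+|x||\re w|+|\re w|^2\big).
\end{equation}
For suitable constants $C,c_0>0$, the function $h_q=-iw+Cw^2$ satisfies $\re h_q\geq c_0(|x|^2+|w|^2)$ on $\bar D$ near $p$.
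\end{Lem}

\begin{proof}
The conormal bundle $\{(Z,s\,\partial\rho(Z)):Z\in M,\ s\in\R\setminus0\}$ is Lagrangian for $\re\omega$, where $\omega$ is the holomorphic symplectic form. Its complex tangent spaces are therefore the kernels of the restriction of the closed form $\im\omega$. Differentiating $s\,\partial\rho$ shows that they project isomorphically onto the Levi kernels. Hence they integrate to a foliation by complex manifolds, which project onto the leaves in $M$. In particular, a real multiple of $\partial\rho$ is holomorphic along each leaf.

Straighten the leaf through $q$, and choose $w$ so that $dw$ is an imaginary multiple of $\partial\rho$ along it. Then the graphing function of $M$ vanishes to second order along the leaf. A linear change of $x$, and the addition to $w$ of a quadratic form in $x$, give \eqref{model}. The last assertion follows from $\im w\geq|x|^2/2-C'|\re w|^2$.
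\end{proof}

\emph{Step 1. We may assume that $f$ is an immersion on each leaf.} Small translates of the leaves in directions close to $(0,i)$ lie in $D$. So $f$ is holomorphic on the leaves, and its derivatives along the translates converge uniformly to its derivatives along the leaves. In particular, the latter are continuous on $M$.

Suppose that $f$ is nowhere an immersion on a leaf. Along a curve $\gamma=\gamma_z$, take a real-analytic basis $Y_1(t),\dots,Y_{n-k}(t)$ of the Levi kernel and extend it holomorphically in $t$. We have $Y_j(t)-Y_j(\re t)=O(\im t)$. Also $df(\gamma(t))=o(1/\im t)$, by Cauchy's estimate and the continuity of $f$. Hence the holomorphic function $\bigwedge_jdf(\gamma(t))Y_j(t)$ tends to $0$ at the real axis, and so vanishes identically. Since $z$ is arbitrary, $\Jac f\equiv0$, a contradiction.

\smallskip
\emph{Step 2. No open subset of $M$ is mapped into a real-analytic set of dimension at most $2n$.} Let $M_0$ be a small compact neighborhood of $p$ in $M$. In the coordinates of Lemma \ref{charts} at $q$, put
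\[
\Omega_q=\{Z\in D:\ |\xi|<r,\ \re h_q<\eps\}.
\]
By Step 1, we can choose $r$, then $\eps$, and then a ball $U'$ about $p'$ so that, for all $q$ near $p$, we have $\bar\Omega_q\cap M\subset M_0$ and $f(\bar\Omega_q\cap\{|\xi|=r\})\cap U'=\emptyset$. For $Z'\in U'\setminus f(M_0)$ define
\[
v_q(Z')=\sup\big(\{-\eps\}\cup\{-\re h_q(Z):Z\in\Omega_q,\ f(Z)=Z'\}\big).
\]
By compactness, the supremum is attained, and $v_q$ is negative and upper semicontinuous.

Suppose that $v_q(Z')>-\eps$ is attained at $Z$. Then $Z$ is isolated in its fiber. Otherwise $\re h_q$ would be constant on a positive-dimensional component of the fiber in $\Omega_q$, and that component would be compact. So $f$ is a finite branched covering near $Z$. The maximum of $-\re h_q$ over its local fibers is a plurisubharmonic minorant of $v_q$ which agrees with $v_q$ at $Z'$. It follows that $v_q$ is plurisubharmonic.

Now suppose that $f(M_0)$ lies in a real-analytic set $S$ of dimension at most $2n=2N-2$. Such a set is polar for the Laplacian, so $v_p$ extends from $U'\setminus S$ to a subharmonic function on $U'$. Letting $Z\to p$ with $f(Z)\notin S$, we see that the extension takes its maximum $0$ at $p'$. This contradicts $v_p<0$.

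\smallskip
\emph{Step 3. Boundary distances.} By Step 2, we may move $p$ so that the Levi form of $M'$ has constant rank $k'$ near $p'$. If $k'=0$, we can take $M'=\{\im w'=0\}$. Then $\Phi=\bar G$ extends by Schwarz reflection along the curves $\gamma_z$ and Lemma \ref{hartogs}(a), and we are done. So let $k'\geq1$.

On each compact subset of $U'\setminus M'$, the functions $v_q$ are bounded above by a negative constant independent of $q$, because the preimage of this set stays away from $M$. Consider a side of $M'$ which is not pseudoconvex at $p'$. Each of its points near $p'$ is the center of an analytic disc in that side whose boundary lies in a fixed compact subset of $U'\setminus M'$. Thus $v_p$ is bounded away from $0$ there, and $f(Z)$ cannot lie on that side for $Z$ near $p$. Since $\Jac f\not\equiv0$, exactly one side $D'$ is pseudoconvex, and $f(Z)\in\bar D'$ for $Z$ near $p$. In particular, Lemma \ref{charts} applies to $M'$ and gives functions $h'_{q'}$.

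Let $Z\in D$ be near $p$, and let $q\in M$ and $q'\in M'$ be the points nearest to $Z$ and $f(Z)$. Hopf's lemma for $v_q$ gives, if $f(Z)\notin M'$,
\[
\dist(f(Z),M')\leq-Cv_q(f(Z))\leq C\re h_q(Z)\leq C\dist(Z,M).
\]
The harmonic functions $\re h'_{q'}\circ f$ are nonnegative, and are bounded below by a positive constant at a fixed point of $D$. Harnack's inequality and Hopf's lemma give $\dist(Z,M)\leq C\re h'_{q'}(f(Z))\leq C\dist(f(Z),M')$. Thus
\begin{equation}\label{comp}
\dist(f(Z),M')\asymp\dist(Z,M).
\end{equation}

\smallskip
\emph{Step 4. Convergence of tangent hyperplanes.} We claim that $k'=k$ and that $f$ maps leaves into leaves. We also claim that, on the set $\{\chi=\bar z\}\subset\cM^+$ near $(p,\bar p)$, we have $\Delta\neq0$ and
\begin{equation}\label{slope}
c(Z,\zeta)\to Q'_{z'}(F(q),\ov{f(q)})\qquad\text{as }Z\to q\in M .
\end{equation}

Let $Z_\nu\in D$ tend to $q$. It suffices to verify the claims along a subsequence. Put $\delta=\delta_\nu=\dist(Z_\nu,M)$. Use the coordinates of Lemma \ref{charts} at the points nearest to $Z_\nu$ and $f(Z_\nu)$, write $f=(X,\Xi,W)$ in them, and set
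\[
f_\nu(x,\xi,w)=(\delta^{-1/2}X,\ \Xi,\ \delta^{-1}W)(\delta^{1/2}x,\ \xi,\ \delta w).
\]
These mappings are eventually defined on each compact subset of a domain $\{\im w>(1+C|\xi|)|x|^2,\ |\xi|<r_1\}$. We may assume that the rescaled points $Z_\nu$ converge to a point $(0,0,w_0)$ of this domain. Let $h'$ be the function of Lemma \ref{charts} in the target coordinates. The functions $\delta^{-1}h'\circ f$ have positive real part and are bounded at $Z_\nu$, by \eqref{comp}. So after rescaling they are locally uniformly bounded. Since $|W|+|X|^2\leq C|h'\circ f|$, the same is true of the $f_\nu$.

Let $f_\infty=(X_\infty,\Xi_\infty,W_\infty)$ be a limit. The restriction of $f$ to the leaf through $q$ is $\xi\mapsto(0,\Xi_\infty,0)$. Hence $f$ maps leaves into leaves, and $\Xi_\infty$ depends only on $\xi$. It is an immersion by Step 1, so $k'\leq k$.

Let $\rho_0=\im w-|x|^2$. By \eqref{model} and \eqref{comp}, the mapping $g=(X_\infty,W_\infty)|_{\xi=0}$ sends the Siegel domain $\{\rho_0>0\}\subset\C^{k+1}$ into that of $\C^{k'+1}$, and
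\begin{equation}\label{comp0}
\rho_0\circ g\asymp\rho_0 .
\end{equation}
If $k'<k$, a fiber of $g$ is an analytic set of positive dimension on which $\rho_0$ is bounded below. In the ball model it clusters at only one boundary point, contrary to the maximum principle. Hence $k'=k$.

Let $\tilde g$ be $g$ followed by the Cayley transform onto the ball. Then $1-|\tilde g|^2\leq C\rho_0$, and the Schwarz lemma gives $|d\tilde g|\leq C\rho_0^{-1/2}$ on bounded sets. So $\tilde g$ has continuous boundary values, which form a nonconstant CR mapping into the sphere. A nonconstant continuous CR mapping between smooth strictly pseudoconvex hypersurfaces in $\C^{k+1}$ is a smooth local diffeomorphism \cite{PT}, and a local CR diffeomorphism of the sphere is induced by an automorphism of the ball \cite{A}, \cite{P}. Thus $g$ is a projective automorphism of the Siegel domain, and $\rho_0\circ g=\rho_0/|e|^2$ for a suitably normalized affine denominator $e$. By \eqref{comp0}, $e$ is constant. Hence $g$ is affine, and comparing both sides shows that $\partial_wX_\infty=0$.

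We have shown that $df_\infty(0,0,w_0)$ is invertible and maps $\partial_w$ to a multiple of $\partial_W$. The hyperplane spanned by the $L_j$ at $Z_\nu$, with $\chi=\bar z_\nu$, has the form $dw=O(\delta)dx+O(\delta)d\xi$. After rescaling it becomes $dw=O(\delta^{1/2})dx+O(1)d\xi$, so it stays uniformly transversal to $\partial_w$. Its image under $df_\nu$ therefore stays uniformly transversal to $\partial_W$. Undoing the scaling, we find that the image of the original hyperplane under $df(Z_\nu)$ is $dW=O(\delta^{1/2})dX+O(\delta)d\Xi$. This converges to $T^c_{f(q)}M'$, and the claims follow.

\smallskip
\emph{Step 5. Reflection in the space of leaves.} Let $\ell'\colon M'\to\R^{2k+1}$ be a real-analytic submersion whose fibers are the leaves. The graph of $Z'\mapsto Q'_{z'}(z',\bar Z')$ over $M'$ is a real-analytic CR submanifold of $\C^N\times\C^n$, whose complex tangent spaces project onto the Levi kernels. So $\ell'$ is a real-analytic CR mapping on this graph and extends holomorphically to a neighborhood of it.

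By Step 4, $\ell'(f,c)\circ\hat\gamma_z$ is holomorphic in a half-disc and has the real boundary values $\ell'\circ f\circ\gamma_z$. It extends to the disc by Schwarz reflection. For $\im t>0$ it is also real-analytic in $y=(\re z,\im z)$, so Lemma \ref{hartogs}(a) shows that $\ell:=\ell'\circ f$ is real-analytic on $M$ near $p$. By Step 2 it has rank $2k+1$ somewhere, and we move $p$ to such a point. Then $\ell$ is a submersion whose fibers are the leaves of $M$. We normalize so that $p$, $p'$ and $\ell(p)$ are $0$.

Let $\pi,\pi'\colon\C^N\to\C^{n-k}$ be linear mappings which restrict to coordinates on the leaves of $M$ and $M'$. The inverse $\cE(\mu,s)$ of the chart $(\ell',\pi')$ of $M'$ is holomorphic in $s$ and extends holomorphically in $\mu$. By complexification, $(\mu,s,\tilde s)\mapsto(\cE(\mu,s),\bar\cE(\mu,\tilde s))$ parametrizes $\cM'$, and $(\ell(Z,\zeta),\pi(Z),\bar\pi(\zeta))$ are coordinates on $\cM$. The uniqueness principle gives $f(Z)=\cE(\ell(Z,\zeta),\pi'(f(Z)))$ for $(Z,\zeta)\in\cM$ with $Z\in\bar D$. Hence the holomorphic mapping
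\[
\Psi(Z,\zeta):=\bar\cE(\ell(Z,\zeta),\bar\pi(\zeta)),
\]
which is defined on a full neighborhood of $0$ in $\cM$, satisfies $(f(Z),\Psi(Z,\zeta))\in\cM'$ for $Z\in\bar D$.

The point $(0,\Psi(0,\zeta))\in\cM'$ has parameters $(\ell(0,\zeta),0,\bar\pi(\zeta))$, and these are also the coordinates of $(0,\zeta)\in\cM$. So $\Psi(0,\cdot)$ is an immersion into $\{\tau'=\bar Q'(\chi',0)\}$. We can therefore use $Z$ and the $\chi'$-component of $\Psi$ as coordinates on $\cM$. In these coordinates, the $\tau'$-component of $\Psi$ is a holomorphic extension of $\bar Q'(\chi',f(Z))$. Thus $\Phi$ extends at $p$, and Theorem \ref{dense} is proved.\qed

\section{Proofs of Theorems \ref{Main-1} and \ref{Main-2}}\label{sec-main}

\begin{proof}[Proof of Theorem $\ref{Main-2}$]
Shrink $M$ so that it is connected and of finite type everywhere. The set $\Sigma$ of nonregular points is closed, and $\Sigma\neq M$ by Theorem \ref{dense}. Let $X$ be a smooth section of $T^cM$. If $b$ is smooth and $b|_\Sigma$ has a local maximum at $q\in\Sigma$, then $Xb(q)=0$, by Theorem \ref{propagate}. According to Bony's theorem \cite[Th\'eor\`eme 2.1]{Bo}, this property implies that $\Sigma$ is invariant under the flow of $X$. Since the sections of $T^cM$ are bracket generating, $\Sigma$ is open, and hence empty. So $p$ is regular. Finally, \eqref{unit} and \eqref{ident} give
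\[
\rho'(f(Z),\ov{f(Z)})=iu\cdot\big(\Phi(F,\bar z,\bar Q(\bar z,Z))-\Phi(F,\bar z,\bar w)\big).
\]
As $\Phi_\tau\neq0$, the modulus of this is comparable to $|\bar Q(\bar z,Z)-\bar w|\asymp\dist(Z,M)$.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{Cor}$]
Use normal coordinates at $p'$. Let $\lambda(Z')$ be the vector of Taylor coefficients of $\bar Q'(\chi',Z')$ in $\chi'$ up to a large order. Its first component is $w'$, and $\lambda(0)=0$. The mapping $\lambda$ is an immersion, is finite, or has generic rank $N$ if $M'$ is, respectively, finitely nondegenerate, essentially finite, or holomorphically nondegenerate (\cite{BER}, Chapters IX and XI). Since $\Phi$ extends,
\[
\Lambda:=\lambda\circ f
\]
extends holomorphically across $p$. If $\lambda$ is an immersion, then $f$ extends as well. In general, the graph of $f$ over $\bar D$ lies in an irreducible component $Y$ of the analytic set $\{(Z,Z'):\lambda(Z')=\Lambda(Z)\}$. If $\lambda$ has generic rank $N$, this set coincides with the graph near a generic point of the latter. Hence $\dim Y=N$.
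\end{proof}

\begin{proof}[Proof of Theorem $\ref{Main-1}$]
We keep the notation just introduced. Now $\lambda$ is finite, so for suitable small neighborhoods $Y\to U$ is a finite branched covering. It is unbranched outside some complex hypersurface $S\subset U$. Following an idea of Diederich and Pinchuk \cite{DP1}, we shall replace $M$ and $M'$ by pseudoconvex hypersurfaces built from $\Lambda$ and $\lambda$.

First, $\Lambda$ is finite. Indeed, by \eqref{ident}, the identity $w'=\Phi(z',\chi,\bar Q(\chi,Z))$ holds on the graph of $f$, and hence on $Y$. If $\Lambda(Z)=0$, then $(Z,0)\in Y$, so $\Phi(0,\chi,\bar Q(\chi,Z))\equiv0$. Since $\Phi_\tau\neq0$, we get $\bar Q(\chi,Z)\equiv\bar Q(\chi,0)$. Then $Z=0$, because $M$ is essentially finite.

The first component $G=\bar\Phi(0,\cdot)$ of $\Lambda$ satisfies $dG(0)=A(0)\,dw$, where $A(0)$ is real and nonzero by Lemma \ref{atreg}. Changing the sign of $w'$ if necessary, we may take $G$ as the coordinate $w$.

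Let $I$ and $\bar I$ be the ideals in $\C\{Z',\zeta'\}$ generated by $\lambda(Z')$ and $\bar\lambda(\zeta')$. If $\lambda$ was taken to sufficiently high order, then $\bar Q'\in I$ and $Q'\in\bar I$. We have $\bar Q'-\tau'=u_1(w'-Q')$ with $u_1(0)=1$, so
\[
u_1w'-\bar Q'=u_1Q'-\tau'\in I\cap\bar I .
\]
The two ideals involve separate variables, so $I\cap\bar I=I\bar I$. On $M'$ we have $\bar Q'=\bar w'$, and hence $|\im w'|\leq C|\lambda|^2+|w'|/10$ near $0$. Consequently
\begin{equation}\label{thin}
|\im w|\leq C|\Lambda|^2+|w|/10\quad\text{on }M.
\end{equation}
Suppose that $|\arg w-\pi/2|<\pi/4$ and $|\Lambda(Z)|^2<\eps^2|w|$, where $\eps$ and $|w|$ are small. Then $Z$ is close to $0$, since $\Lambda$ is finite. By \eqref{thin}, a segment of fixed small length issuing from $Z$ in the direction $(0,i)$ does not meet $M$. It ends in $D$, so $Z\in D$.

Consider the analytic set $\mathcal X=\{(Z,s,y):w=s^2,\ \Lambda(Z)=sy\}$ and the ball $B_\eps$ about the origin. By L\^e's fibration theorem \cite{Le}, for $0<\eta\ll\eps\ll1$ the function $s$ is a locally trivial fibration of $\mathcal X\cap B_\eps\cap\{0<|s|<\eta\}$ over the punctured disc. The trivializations come from Thom's isotopy lemma for a Whitney stratification, so they can be chosen to preserve the analytic subset $\{Z\in S\}$.

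The parts over $\{0<\arg s<\pi/2\}$ and $\{\pi/8<\arg s<3\pi/8\}$ project biholomorphically onto open sets $T\supset T_0$ in $U$. We have $T_0\subset D$, and the inclusion $T_0\setminus S\subset T\setminus S$ is a homotopy equivalence. So the section $f$ of $Y$ over $T_0\setminus S$ extends to $T\setminus S$. By Riemann's theorem, we obtain a holomorphic mapping $\tilde f$ on $T$ with $\lambda\circ\tilde f=\Lambda$. It tends to $0$ at $0$, because $\lambda$ is finite.

Near $0$, the set $T$ contains $\{\im w>0,\ |\Lambda|^2<\eps^2|w|/4\}$. For $C_1>4/\eps^2$, it therefore contains $\{\im w\geq C_1|\Lambda|^2\}\setminus\{0\}$. Thus $\tilde f$ induces a continuous CR mapping
\[
\{\im w=C_1|\Lambda|^2\}\to\{\im w'=C_1|\lambda|^2\}.
\]
These real-analytic hypersurfaces contain no complex curves, since $\Lambda$ and $\lambda$ are finite. By the theorem of \cite{DP2} quoted in the introduction, $\tilde f$ extends holomorphically to a neighborhood of $0$. It agrees with $f$ near $(0,iy)$ for small $y>0$, so it is the required extension.
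\end{proof}

\section{Proof of Theorem \ref{Main-3}}

Use adapted coordinates with $E=\{w=0\}$. For all small $\eta$, the side $D$ contains the product of a fixed polydisc with $\{|w-i\eta|<\eta/2\}$. By Lemma \ref{hartogs}(b), if $\Phi$ or $f$ extends at one point of $E$ near $p$, then it extends at $p$. We may therefore move $p$ along $E$.

By (ii), we can assume that $E'=f(E)$ is a complex hypersurface in $M'$. We choose adapted coordinates with $E'=\{w'=0\}$ and $F(z,0)=z$. Then $|\im w|=o(|\re w|)$ on $M$ as $Z\to0$, and similarly on $M'$.

Near $p$, every point of $M\setminus E$ is minimal. Indeed, a complex hypersurface in $M$ is a Segre variety along which the Levi form vanishes, and on a generic curve $\gamma_z$ the Levi form has an isolated zero at $t=0$. By the proof of Theorem \ref{Main-2}, all points of $M\setminus E$ near $p$ are regular.

\smallskip
\emph{Step 1. The component $G$.} We first show that $M'$ is minimal at $f(q)$ for $q\in M\setminus E$. Otherwise, in normal coordinates at $f(q)$, the function $G=\bar\Phi(0,\cdot)$ would be holomorphic near $q$, with $dG(q)\neq0$ and $|\im G|\leq|\re G|$ on $M$. Then $d\re G\neq0$ on $T_qM$, and $M\cap\{G=0\}=M\cap\{\re G=0\}$ would be a complex hypersurface through $q$, which is impossible. Hence $G\neq0$ on $M\setminus E$. Also $M'$ is not Levi flat, so $M'\setminus E'$ is minimal near $p'$.

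We now use the argument principle for functions with boundary values in a double sector, a situation studied in \cite{ABR}. Let $D_z=\{w:(z,w)\in D,\ |w|<r\}$. After moving $p$, we can choose $r$ so that $|G|\geq\eta>0$ on the circular part of $\partial D_z$ for small $z$. The rest of $\partial D_z$ is mapped into $\{|\im w'|\leq|\re w'|\}$. So the number of solutions of $G(z,w)=iy$ in $D_z$ is independent of $z$ and of $y\in(0,\eta)$. It bounds the number of zeros of $G(z,\cdot)$ in $D_z$. Move $p$ to a point $(z,0)$ for which the latter number is largest. By Rouch\'e's theorem, the zeros for nearby $z$ stay away from $w=0$. Thus we may assume that $G\neq0$ on $\bar D\setminus E$, and we can define $\log G$ there.

The function $\arg G$ is bounded on $\partial D_z\setminus\{0\}$, say by $C_2$, uniformly in $z$. Since $\log|G|\to-\infty$ as $w\to0$, the boundary of the open set $\log G(z,D_z)$ lies in the strip $\{|\im|\leq C_2\}$. This open set lies in a left half-plane, so it is itself contained in the strip. Thus $\arg G$ is bounded.

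Changing the sign of $w'$ if necessary, we may assume that $\arg G$ tends to $0$ and to $l\pi$, where $l\in\Z$, as $Z\to0$ on the halves $\re w>0$ and $\re w<0$ of $M$. Write
\[
\log G=l\log w+h .
\]
Then $\im h$ is bounded and tends to $0$ as $Z\to0$ in $M\setminus E$. By the two-constants theorem on $D_z$, it does so in $D$ as well. Let $S$ be the sector $\vartheta<\arg w<\pi-\vartheta$, where $\vartheta=\pi/(4\max(|l|,1))$. The Schwarz lemma and Cauchy's estimates on a wider sector give
\begin{equation}\label{sector}
wh_w\to0,\quad h_z=O(1),\quad F_z\to\mathrm{Id},\quad wF_w\to0\qquad\text{as }Z\to0,\ w\in S .
\end{equation}
In particular $|G(0,iy)|=y^{l+o(1)}$, so $l\geq0$.

\smallskip
\emph{Step 2. The set $V$ stays away from $p$.} Form the objects of Section \ref{prelim} in the present coordinates. Let $U_1=\{|z|<r_1,\ |w|<r_2\}$ with $r_2\ll r_1\ll1$, so that $|F-z|<r_1/4$ on $\bar D\cap\bar U_1$. Let $U'=\{|z'|<r_1/2,\ |w'|<\eta\}$, where $\eta$ is less than the minimum of $|G|$ on $\bar D\cap\bar U_1\cap\{|w|=r_2\}$. Then each component $W$ of $D\cap U_1\cap f^{-1}(U'\setminus M')$ is mapped properly onto one of the two sides of $M'$ in $U'$. We show that the degree is one.

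On each side, $\log w'$ has a continuous branch. So $\log G$ is constant on the fiber of $W$ over $(0,\pm i\eta/2)$, with imaginary part in $\pi/2+\pi\Z$. Since $\im h$ is small, it follows that $l\geq1$ and that $w\in S$ on this fiber. For $w\in S$ with $|w|<r_2$, the equation $F(z,w)=0$ has exactly one solution $z(w)$ in $|z|<r_1$, by Rouch\'e's theorem. By \eqref{sector}, the derivative of $\log G(z(w),w)$ with respect to $\log w$ is close to $l$. Hence this function of $\log w$ is univalent on the half-strip where it is defined. The fiber is therefore a single simple point, and $\Jac f\neq0$ on $W$.

It follows that $f$ maps $V\cap U_1\cap f^{-1}(U')$ into $M'\setminus E'$. The fibers of $f$ on this set are compact, since $V$ has no limit points in $M\setminus E$, and hence they are finite. If the set were nonempty, $M'\setminus E'$ would contain a complex hypersurface. So $p\notin\bar V$.

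\smallskip
\emph{Step 3. Reflection along the curves $\gamma_z$.} Fix a small $z$, and regard $a$, $c_\alpha$, $\Delta$ and $\Jac f$ as functions of $t\in H$ by means of $\hat\gamma_z$. By Step 2, $a$ is holomorphic in $H$ and continuous on $\bar H\setminus\{0\}$.

Since $E\subset M$, we have $Q_z=O(|w|)$ on $\cM$. For $t=iy$, it follows from \eqref{sector} that $\Delta$ is close to $1$, that $c=O(|G|)$, and that $w(G_w-c\cdot F_w)/G$ is close to $l$. Hence both $g=\Delta$ and $g=\Jac f$ satisfy $|g(iy)|\geq y^C$ for small $y$. By Cauchy's estimates, they also satisfy $|g(t)|\leq(\im t)^{-C}$. For $0<y<2r$, apply the Poisson inequality to $\log|g|$ on the half-disc $\{|t-iy|<4r,\ \im t>y\}$, at the point $i(y+r)$. This gives $\int_{-2r}^{2r}\big|\log|g(x+iy)|\big|\,dx\leq Cr\log(1/y)$. Therefore, for small $r$,
\begin{equation}\label{logint}
\iint_{|t|<2r,\ \im t>0}\big|\log|g|\big|\,dx\,dy\leq Cr^2\log(1/r).
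\end{equation}
By \eqref{defA}, the same holds for $g=a$.

Let $J(r)=\int_0^\pi\log|a(re^{i\varphi})|\,d\varphi$, and let $\nu(r)$ be the number of zeros of $a$ with $r<|t|<r_0$. The function $J$ is continuous. Cauchy's theorem for $t^{-1}\log a$ on half-annuli without zeros shows that $rJ'(r)$ is the variation of $\arg a$ along the semicircle of radius $r$. Since $\arg a$ varies by at most $1/5$ on each half of the diameter, the argument principle gives $rJ'(r)=-2\pi\nu(r)+O(1)$. If $\nu$ were unbounded, then $J(r)/\log(1/r)\to+\infty$, contrary to \eqref{logint}. So $a$ has finitely many zeros, and we shrink $H$ so that it has none in $\bar H\setminus\{0\}$.

By Lemma \ref{poles}, the $c_\alpha$ are now holomorphic in $H$. By Lemma \ref{atreg}(b), the function $\log^+(R^{|\alpha|}|c_\alpha|)$, extended by zero to $\im t<0$, is subharmonic in a punctured disc. In $H$ it is at most $C_\alpha\big(\log(1/\im t)+\big|\log|\Delta|\big|\big)$. By the mean value inequality and \eqref{logint}, it is $O(\log(1/|t|))$. The Phragm\'en--Lindel\"of principle then shows that $c_\alpha$ is bounded in $H$.

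Lemma \ref{curve} now applies. For each small $z$ there is an integer $j$ such that $\Phi(z',\bar z,\tau)$ extends to $\{|z'|<R/8,\ |\tau|<1/j\}$ with modulus at most $j$. By the theorems of Montel and Baire, one $j$ serves for an open set of $z$. Lemma \ref{hartogs}(b) shows that $\Phi$ extends at $p$.

\smallskip
\emph{Step 4. Extension of $f$.} Suppose that $M'$ is holomorphically nondegenerate, and let $\lambda$, $\Lambda$ and $Y$ be as in Section \ref{sec-main}. In particular, $G$ is holomorphic and $\dim Y=N$. The graph of $f|_E$ is an irreducible component of $Y\cap\{w=0\}$. Moving $p$ along $E$, we may therefore assume that, near $(p,p')$, the projection $Y\to U$ is finite and is unbranched outside $E$. We may also assume, after a change of $w$, that $G=w^l$. Then there are an integer $d\geq1$ and a holomorphic germ $\tilde f(z,s)=(\tilde F(z,s),s^{dl})$ which equals $f(z,s^d)$ for $s$ in a sector.

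Let $\omega^d=1$. Since $\tilde F(\cdot,0)$ is locally invertible, there is a biholomorphic germ $\sigma(z,s)=(z+O(s),s)$ with $\tilde f\circ\sigma(z,s)=\tilde f(z,\omega s)$. It preserves $\lambda\circ\tilde f=\Lambda(z,s^d)$. The operator $\sigma^*-1$ on $\C[[z,s]]$ raises the order in $s$. Hence $\log\sigma^*$ is a well-defined formal vector field, and it annihilates $\Lambda(z,s^d)$. This mapping has generic rank $N$, so the vector field is zero and $\sigma$ is the identity.

Thus $\tilde f$ is a holomorphic function of $(z,s^d)$, and $f$ extends across $p$. By the theorem of Hanges and Treves \cite{HT}, holomorphic extendability of CR functions propagates along the connected complex submanifold $E\subset M$. This proves Theorem \ref{Main-3}.\qed

\begin{Rem}\label{rank}
In \cite{E} and in the results of \cite{EH} and \cite{HMM} as quoted there, condition (i) is replaced by the requirement that $f$ not collapse $M$ into the complex hypersurface $f(E)$. Near a point where $f|_E$ is an immersion, the two conditions are equivalent. Indeed, if $\Jac f\equiv0$, then $G$ is constant along the curves $F=\mathrm{const}$ over a sector in the $w$-plane. These curves tend to $E$, so $G\equiv0$.
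\end{Rem}

\begin{thebibliography}{HMM}

\bibitem[A]{A} H. Alexander, \emph{Holomorphic mappings from the ball and polydisc}, Math. Ann. \textbf{209} (1974), 249--256.

\bibitem[ABR]{ABR} S. Alinhac, M. S. Baouendi and L. P. Rothschild, \emph{Unique continuation and regularity at the boundary for holomorphic functions}, Duke Math. J. \textbf{61} (1990), 635--653.

\bibitem[BER]{BER} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild, \emph{Real Submanifolds in Complex Space and Their Mappings}, Princeton Univ. Press, 1999.

\bibitem[BJT]{BJT} M. S. Baouendi, H. Jacobowitz and F. Treves, \emph{On the analyticity of CR mappings}, Ann. of Math. \textbf{122} (1985), 365--400.

\bibitem[BR]{BR} M. S. Baouendi and L. P. Rothschild, \emph{Germs of CR maps between real analytic hypersurfaces}, Invent. Math. \textbf{93} (1988), 481--500.

\bibitem[Bo]{Bo} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969), 277--304.

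\bibitem[DF]{DF} K. Diederich and J. E. Forn\ae ss, \emph{Proper holomorphic mappings between real-analytic pseudoconvex domains in $\C^n$}, Math. Ann. \textbf{282} (1988), 681--700.

\bibitem[DP1]{DP1} K. Diederich and S. Pinchuk, \emph{Reflection principle in higher dimensions}, Doc. Math., Extra Vol. ICM 1998, Vol. II, 703--712.

\bibitem[DP2]{DP2} K. Diederich and S. Pinchuk, \emph{Regularity of continuous CR maps in arbitrary dimension}, Michigan Math. J. \textbf{51} (2003), 111--140.

\bibitem[Do]{Do} A. Dor, \emph{Proper holomorphic maps between balls in one co-dimension}, Ark. Mat. \textbf{28} (1990), 49--100.

\bibitem[E]{E} P. Ebenfelt, \emph{On the analyticity of CR mappings between nonminimal hypersurfaces}, arXiv:math/0009010.

\bibitem[EH]{EH} P. Ebenfelt and X. Huang, \emph{On a generalized reflection principle in $\C^2$}, in: Complex Analysis and Geometry, Ohio State Univ. Math. Res. Inst. Publ. \textbf{9}, de Gruyter, 2001.

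\bibitem[ES]{ES} P. Ebenfelt and D. N. Son, \emph{CR transversality of holomorphic mappings between generic submanifolds in complex spaces}, Proc. Amer. Math. Soc. \textbf{140} (2012), 1729--1738.

\bibitem[Ed]{Ed} A. Edigarian, \emph{On the extension of proper holomorphic mappings between domains with real-analytic boundaries}, arXiv:2612.38749.

\bibitem[HT]{HT} N. Hanges and F. Treves, \emph{Propagation of holomorphic extendability of CR functions}, Math. Ann. \textbf{263} (1983), 157--177.

\bibitem[Hu]{Hu} X. Huang, \emph{Schwarz reflection principle in complex spaces of dimension two}, Comm. Partial Differential Equations \textbf{21} (1996), 1781--1828.

\bibitem[HMM]{HMM} X. Huang, J. Merker and F. Meylan, \emph{Mappings between degenerate real analytic hypersurfaces in $\C^n$}, Contemp. Math. \textbf{251} (2000), 321--338.

\bibitem[L\^e]{Le} L\^e D\~ung Tr\'ang, \emph{Some remarks on relative monodromy}, in: Real and Complex Singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977, 397--403.

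\bibitem[Lew]{Lew} H. Lewy, \emph{On the boundary behavior of holomorphic mappings}, Accad. Naz. Lincei \textbf{35} (1977), 1--8.

\bibitem[Me]{Me} J. Merker, \emph{On envelopes of holomorphy of domains covered by Levi-flat hats and the reflection principle}, Ann. Inst. Fourier \textbf{52} (2002), 1443--1524; arXiv:math/0403539.

\bibitem[P]{P} S. I. Pinchuk, \emph{On the analytic continuation of holomorphic mappings}, Math. USSR-Sb. \textbf{27} (1975), 375--392.

\bibitem[PT]{PT} S. I. Pinchuk and Sh. I. Tsyganov, \emph{The smoothness of CR-mappings between strictly pseudoconvex hypersurfaces}, Math. USSR-Izv. \textbf{35} (1990), 457--467.

\bibitem[R]{R} R. M. Range, \emph{The Carath\'eodory metric and holomorphic maps on a class of weakly pseudoconvex domains}, Pacific J. Math. \textbf{78} (1978), 173--189.

\bibitem[Tr]{Tr} J.-M. Tr\'epreau, \emph{Sur le prolongement holomorphe des fonctions CR d\'efinies sur une hypersurface r\'eelle de classe $C^2$ dans $\C^n$}, Invent. Math. \textbf{83} (1986), 583--592.

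\bibitem[W]{W} S. M. Webster, \emph{On the reflection principle in several complex variables}, Proc. Amer. Math. Soc. \textbf{71} (1978), 26--28.

\end{thebibliography}

\end{document}
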